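\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\par\noindent\textbf{Proof.~}}
\newcommand{\qedd}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.~}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title{Hypersurfaces with constant mean curvature\\ diffeomorphic to $\R^n$, and their index growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

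\begin{abstract}
\noindent For all large $n$ we construct a properly embedded hypersurface of $\R^{n+1}$ with constant mean curvature (cmc) $1$ which is diffeomorphic to $\R^n$. Thus the theorems of Meeks and of Korevaar, Kusner and Solomon on cmc surfaces of finite topology fail in high dimensions. We compute the exact index growth of the examples, which is not linear. In hyperbolic space we give examples diffeomorphic to $\R^n$ for every $n\ge3$ and every cmc greater than $1$.

\medskip
\noindent\textbf{Résumé.~} Pour tout $n$ assez grand, nous construisons une hypersurface de $\R^{n+1}$ proprement plongée, à courbure moyenne constante non nulle et difféomorphe à $\R^n$, et nous donnons un équivalent de son indice dans les grandes boules. Dans l'espace hyperbolique, de tels exemples existent dès que $n\ge3$.
\end{abstract}

\section{Introduction}

The topology of a properly embedded surface with nonzero cmc in $\R^3$ governs its geometry at infinity. Meeks \cite{Me} proved that each annular end stays within a bounded distance of a ray, and that a surface of finite topology cannot have exactly one end. Korevaar, Kusner and Solomon \cite{KKS} then showed that each annular end converges to a Delaunay unduloid. From this, Bérard, de Lima and Rossman \cite{BLR} deduced that the index of a surface of finite topology grows linearly, at a rate determined by the periods of the unduloids.

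In higher dimensions, the asymptotic results of \cite{KKS} and \cite{KKMS} take the boundedness proved by Meeks as a hypothesis, and the index formulas of \cite{BLR} carry a corresponding assumption. This leaves the question of whether an end diffeomorphic to $S^{n-1}\times[0,\infty)$ must be a Delaunay end when $n\ge3$. We show that it need not be, even for the simplest topology. Let $B(R)$ be the ball of radius $R$ about the origin and let $\omega_d$ be the volume of the unit ball of $\R^d$.

\begin{theorem}\label{T:main}
There is an integer $q_0$ such that, for all integers $q\ge q_0$ and $n\ge 2q+2$, there is a properly embedded cmc $1$ hypersurface $M\subset\R^{n+1}$ diffeomorphic to $\R^n$. It has bounded second fundamental form, it lies at finite Hausdorff distance from a linear subspace of dimension $d=n-q$, and
\begin{equation}\label{E:growth}
\lim_{R\to\infty}\frac{\ind(M\cap B(R))}{R^d}
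=\omega_d^2\Big(\frac{n}{2\pi\sqrt q}\Big)^d .
\end{equation}
\end{theorem}

So in all large dimensions the one-end theorem, the cylindrical boundedness of annular ends, their Delaunay asymptotics, and the linear growth of the index are all false. In hyperbolic space the first three fail as soon as one leaves the case of surfaces treated in \cite{KKMS}, and the proof is elementary.

\begin{theorem}\label{T:hyp}
For every $n\ge3$ and $H>1$ there is a properly embedded cmc $H$ hypersurface of $\HH^{n+1}$ which is diffeomorphic to $\R^n$ and whose asymptotic boundary is a circle.
\end{theorem}

Many complete embedded cmc hypersurfaces of $\R^{n+1}$ are known. Those of Breiner and Kapouleas \cite{BK} have Delaunay ends. The cylinders $\R^d\times S^q$ with $d\ge2$, and the equivariant examples of Hsiang \cite{H} asymptotic to them, have an end whose cross-section is a product of spheres. Niu \cite{N} has recently shown that every noncompact properly embedded example has infinite index.

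\medskip
Here is the idea of the proof of Theorem \ref{T:main}. We start from a cmc hypersurface $\Sigma\subset\R^{2q+2}$ of Hsiang's type, with one singular point modelled on the Simons cone over $S^q\times S^q$. This singularity can be smoothed in two ways, by filling in either sphere. We smooth $\Sigma\times\R$ in one way along half of its singular line and in the other way along the other half. The cross-section at infinity becomes
$(B^{q+1}\times S^q)\cup(S^q\times B^{q+1})=S^{2q+1}$.
Near the singular line the hypersurface is found as a graph with infinite boundary values. We never need its precise shape: it is monotone in three directions, and for large $q$ this alone gives a uniform form of strict stability. Away from the line we solve a Helmholtz-type equation. A fixed point argument joins the two parts.

\medskip
\textbf{Remark.~} The two smoothings are cmc versions of the foliations of Bombieri, De Giorgi and Giusti \cite{BDG} and of Hardt and Simon \cite{HS}. Passing from one to the other along a line is the mechanism behind the entire minimal graphs of \cite{BDG} and \cite{Si}; see also Székelyhidi \cite{Sz}. Subsection 4.2 uses Miranda's method of generalized solutions (see \cite[Chapter 16]{G}) and the uniqueness argument of Jenkins and Serrin \cite{JS}. The index is computed by Dirichlet--Neumann bracketing, as in \cite{BLR}. We have not tried to make $q_0$ small, and we leave the Euclidean question open in low dimensions.

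\medskip
Section 2 fixes notation and lists the standard results we use. Section 3 describes $\Sigma$ and its smoothings. Section 4 contains the estimates for the outer and inner pieces. The theorems are proved in Section 5.

\section{Framework}

Let $M$ be a hypersurface with unit normal $\nu$ and second fundamental form $A$. If $M$ bounds a region, $\nu$ points out of it. We write $\cH=\dv_M\nu$, so the normalized mean curvature is $H=\cH/\dim M$. We set
$$L=\Delta+|A|^2,\qquad Q(\phi)=\int_M|\nabla\phi|^2-|A|^2\phi^2,$$
where $\Delta=\dv\nabla$. Solutions of $L\phi=0$ are \emph{Jacobi fields}. The index of a bounded open subset of $M$ is the number of negative Dirichlet eigenvalues of $-L$. If $\chi\phi$ has compact support and vanishes on $\partial M$, then
\begin{equation}\label{E:gs}
Q(\chi\phi)=\int_M\phi^2|\nabla\chi|^2-\chi^2\phi\,L\phi .
\end{equation}

We fix a large integer $q$ and put $m=2q+2$. Points of $\R^{m+1}$ are written $(X,z)$, with $X=(x,y)\in\R^{q+1}\times\R^{q+1}$, and we set $r=|x|$, $\rho=|y|$. \emph{Invariant} means invariant under $O(q+1)\times O(q+1)$. We look for invariant hypersurfaces with $\cH=q$, the value for the cylinder $\rho=1$. Their normal has the form $\nu=(\nu_r\,x/r,\ \nu_\rho\,y/\rho,\ \nu_z)$. Since its Cartesian components are Jacobi fields,
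\begin{equation}\label{E:Lnu}
L\nu_r=q\,r^{-2}\nu_r,\qquad L\nu_\rho=q\,\rho^{-2}\nu_\rho,\qquad L\nu_z=0 .
\end{equation}
We write $\jb t=(1+t^2)^{1/2}$, and $\cB$ denotes the open ball of radius $1/4$ about the origin in $\R^m$. We use three groups of standard facts.

\smallskip
\textbf{(F1)} The graph $z=u(X)$, oriented upwards, has $\cH=q$ when
\begin{equation}\label{E:graph}
-\dv\frac{Du}{\sqrt{1+|Du|^2}}=q .
\end{equation}
Since $\partial\cB$ has $\cH=4(m-1)>q$, the Dirichlet problem on $\cB$ has a unique solution for any continuous data. On a relatively open subset of $\overline\cB$, local bounds for $|u|$ and for the $C^{3,1/2}$ norm of the data give local $C^{3,1/2}$ bounds for $u$. See \cite[Chapters 13, 14, 16]{GT}.

\smallskip
\textbf{(F2)} A \emph{minimizer} is a set which minimizes perimeter minus $q$ times volume under compactly supported changes. The subgraph of a solution of (\ref{E:graph}) is one. Minimizers are compact in $L^1_{\rm loc}$, and the convergence is smooth near smooth boundary points of the limit. A minimizer and its complement each fill a definite fraction of every small ball centered on the boundary. Tangent cones minimize perimeter, and the boundary is smooth where it has a tangent cone lying on one side of a hyperplane. See \cite[Part III]{Ma}. With the Hopf maximum principle this gives the following. If a minimizer contains, or is contained in, a region with smooth connected boundary $S$ of mean curvature $\cH=q$, and its boundary meets $S$, then its boundary contains $S$.

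\smallskip
\textbf{(F3)} Suppose that hypersurfaces with uniformly bounded mean curvature converge as measures to a smooth hypersurface with multiplicity one, and that their boundaries converge in $C^2$ to its boundary. Then they converge locally in $C^{1,a}$ up to the boundary, for some $a>0$ (Allard \cite{Al}).

\section{The model hypersurfaces}

\paragraph{3.1 Preliminary results.}
Let $M$ be a smooth invariant hypersurface of $\R^{m+1}$ or $\R^m$ with $\cH=q$; in the second case put $\nu_z=0$. The subsets $\{r=0\}$ and $\{\rho=0\}$ have codimension at least $q$ in $M$, so they can be removed by cut-off functions in the inequalities below. If $r\nu_r\le1/4$ on $M$, then
$$\Delta\log r=\frac{q-1+\nu_r^2-q\,r\nu_r}{r^2}\ge\frac q{2r^2}.$$
Multiplying by $\psi^2$, integrating by parts and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{E:hardy}
\int_M|\nabla\psi|^2\ge\frac{q^2}{16}\int_M\frac{\psi^2}{r^2}
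\end{equation}
for compactly supported $\psi$ vanishing on $\partial M$. The same holds with $\rho$ in place of $r$.

We call $M$ \emph{monotone} if $\nu_r\le0$, $\nu_\rho\ge0$ and $\nu_z\ge0$.

\begin{lemma}\label{L:stable}
Let $q\ge192$. If $M$ is monotone and lies in $\{|X|\le1/4\}$, then $Q(\phi)\ge q\int_M|X|^{-2}\phi^2$ for every compactly supported Lipschitz function $\phi$ vanishing on $\partial M$.
\end{lemma}

\pf Put $w=\nu_\rho-\nu_r+\nu_z$ and $Y=r^{-2}+\rho^{-2}$. Then $1\le w\le\sqrt3$, and $Lw\le qYw$ by (\ref{E:Lnu}). Write $\phi=w\psi$. By (\ref{E:gs}) and both versions of (\ref{E:hardy}),
$$Q(\phi)\ge\int|\nabla\psi|^2-3qY\psi^2\ge\Big(\frac{q^2}{32}-3q\Big)\int Y\psi^2\ge q\int Y\phi^2 .$$
Since $Y\ge|X|^{-2}$, the lemma follows. \qedd

\paragraph{3.2 A foliation of the ball.}
An invariant hypersurface of $\R^m$ is generated by a profile curve in the $(r,\rho)$-quadrant. In the arclength parameter $s$, with normal $(\nu_r,\nu_\rho)=(-\sin\theta,\cos\theta)$, the equation $\cH=q$ reads
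\begin{equation}\label{E:ode}
r'=\cos\theta,\qquad\rho'=\sin\theta,\qquad
\theta'=q\Big(\frac{\cos\theta}\rho-\frac{\sin\theta}r-1\Big).
\end{equation}
For $0<t<1/4$ let $\gamma_t$ be the solution leaving $(0,t)$ with $\theta=0$, and let $\gamma_{-t}$ be the solution leaving $(t,0)$ with $\theta=\pi/2$. Near their initial points these are the regular radial solutions of the equation for graphs over $x$ or over $y$. They depend smoothly on $t$ and generate smooth hypersurfaces.

Write $(r,\rho)=R(\cos\alpha,\sin\alpha)$ and let a dot denote $R\,d/ds$. Then
$$\dot\alpha=\sin(\theta-\alpha),\qquad
\dot\theta=q\Big(\frac{\cos\theta}{\sin\alpha}-\frac{\sin\theta}{\cos\alpha}-R\Big),\qquad
\dot R=R\cos(\theta-\alpha).$$
At the rest point $p=(\pi/4,\pi/4,0)$, the linearization in the plane $R=0$ has trace $-(2q+1)$ and determinant $4q$, and the third eigenvalue is $1$. So $p$ is hyperbolic, and its unstable manifold is an analytic curve parametrized by $R$. The branch $R>0$ gives a solution $\gamma=\gamma_0$ of (\ref{E:ode}) leaving the origin. It is analytic at $s=0$, with $\theta(0)=\pi/4$ and $\theta'(0)=-q/(3q+1)$. Let $\Sigma$ be the hypersurface generated by $\gamma$ for $s>0$.

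\begin{lemma}\label{L:fol}
Inside $\overline\cB$, the curves $\gamma_t$, $|t|<1/4$, generate monotone hypersurfaces, and $R'>0$ on them after their initial points. They are pairwise disjoint and cover the closed quarter disk except for its two outer corners. As $t\to0$, $\gamma_t\to\gamma$ smoothly away from the origin.
\end{lemma}

\pf While $\rho<1$, equation (\ref{E:ode}) gives $\theta'>0$ at $\theta=0$ and $\theta'<0$ at $\theta=\pi/2$. The same signs hold at initial points on the axes, by l'Hôpital's rule. Hence $0<\theta<\pi/2$ for $s>0$. This gives monotonicity and $R'>0$, so $\gamma_t$ is a polar graph $\alpha=\alpha_t(R)$, $|t|\le R\le1/4$.

For $t\ne0$, the Jacobi field $\langle\partial_t\gamma_t,\nu\rangle$ equals $1$ at $s=0$. By Lemma \ref{L:stable} it has no zero. So $\alpha_t(R)$ is strictly increasing for $t\in[-R,0)$ and for $t\in(0,R]$, with values $0$ at $t=-R$ and $\pi/2$ at $t=R$.

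It remains to prove the convergence. As $t\to0^\pm$, the curve $\gamma_t/|t|$ tends to the profile of an invariant minimal hypersurface meeting an axis orthogonally. Along that profile $(\alpha,\theta)\to(\pi/4,\pi/4)$, by \cite{BDG}. So the orbit of $\gamma_t$ passes arbitrarily close to $p$, with $R>0$, and it then follows the unstable branch. \qedd

We call these hypersurfaces of $\overline\cB$ the \emph{leaves}.

\paragraph{3.3 The singular leaf at large distance.}

\begin{lemma}\label{L:far}
For $q$ large, $\gamma$ is a graph $\rho=f(r)$ over $(0,\infty)$, with $0<f<3/2$ and $|\gamma|$ increasing. As $r\to\infty$, the function $f-1$ and each of its derivatives are $O(r^{-20})$. For $\phi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{E:nomode}
Q(\phi)+q\int_\Sigma\phi^2\ge q\int_\Sigma\frac{\phi^2}{r^2}.
\end{equation}
\end{lemma}

\pf In this proof primes denote $d/dr$, and $C$ is independent of $q$. Put $h=1-f$ and $\kappa=d\theta/ds=(\sin\theta)'$. Let $(0,r_1)$ be the maximal interval on which $f<1$. There $0<\theta<\pi/2$, as above. Initially $\kappa<0$. At a first zero of $\kappa$ we would have $f<r$ and $\kappa'=q\sin\theta\,(r^{-2}-f^{-2})<0$, which is impossible. So $f$ is concave on $(0,r_1)$, with $\theta<\pi/4$ and $rf'\le f<1$. The inequality $\kappa<0$ gives
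$$\frac hf<\frac{f'}r+\frac{f'^2}2\le\frac{3f'}{2r}.$$
Using $f<1$ and $rf'\le f$ again, we obtain on $(0,r_1)$
\begin{equation}\label{E:fb}
h\le e^{-r^2/3},\qquad f^{-2}-1\le3r^{-2}.
\end{equation}

Let $r_*=\sqrt{q/7}$. We claim that $\sin\theta<2rh/f$ on $(0,r_*]$, so that $r_1>r_*$. The inequality holds near $r=0$. At a first point of equality $h>0$, since otherwise $\gamma$ would be tangent to the solution $\rho\equiv1$. At that point (\ref{E:ode}) and (\ref{E:fb}) give
$$(\sin\theta)'\le-q\,\frac hf,\qquad
\Big(\frac{2rh}f\Big)'\ge-\frac{2rf'}{f^2}\ge-4\sqrt2\,\frac{r^2}{f^2}\,\frac hf\ge-6(r^2+3)\frac hf .$$
This is impossible for $r\le r_*$ and $q$ large, which proves the claim. In particular $h(r_*)$ and $h'(r_*)$ are exponentially small in $q$.

For $r\ge r_*$, as long as $|h|+|h'|\le1/2$, equation (\ref{E:ode}) gives
$$\Big|h''+\frac qrh'+qh\Big|\le Cq\,(h^2+h'^2).$$
Let $E=h'^2+qh^2+100\,hh'/r$. For large $q$ its ratio to $h'^2+qh^2$ is close to $1$, and
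$$E'\le-\frac{2q-100}rh'^2-\frac{100q}rh^2-\frac{100(q+1)}{r^2}hh'+CqE^{3/2}.$$
Since $r^2\ge q/7$, the third term is at most $(qh'^2+Ch^2)/r$. Therefore $E'\le-50E/r+CqE^{3/2}$. The quantity $r^{40}E$ is exponentially small at $r_*$, so it is nonincreasing from then on. Thus the graph continues for all $r$, with $|h|+|h'|\le r^{-20}$ for $r\ge r_*$. The equation then bounds the higher derivatives.

We now have $|\theta|\le\pi/4$, $r\nu_r\le1/4$ and $f^{-2}-1\le3r^{-2}$ on all of $\Sigma$. Write $\phi=\nu_\rho\psi$. By (\ref{E:gs}), (\ref{E:Lnu}) and (\ref{E:hardy}),
$$Q(\phi)+q\int\phi^2=\int\nu_\rho^2\big(|\nabla\psi|^2-q(f^{-2}-1)\psi^2\big)
\ge\Big(\frac{q^2}{32}-3q\Big)\int\frac{\psi^2}{r^2},$$
which gives (\ref{E:nomode}). \qedd

We choose $q_0\ge192$ so that Lemma \ref{L:far} holds for all $q\ge q_0$. From now on $q$ is fixed and constants may depend on it.

\paragraph{3.4 Graphs over $\Sigma\times\R$.}
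Invariant functions on $\Sigma\times\R$ are functions of $(s,z)\in(0,\infty)\times\R$. Define $s_0$ by $|\gamma(s_0)|=1/4$. Choose a smooth map $\Xi(s,v)$ into the $(r,\rho)$-plane with $\Xi(s,0)=\gamma(s)$ and $\langle\partial_v\Xi(s,0),\nu\rangle=1$, as follows. For $s\le2s_0$ it is the rotation of $\gamma(s)$ about the origin through the angle $v/\langle\gamma,\gamma'\rangle$. For $s\ge3s_0$ it is $\gamma+v\nu$. In between we interpolate. For each $s_1>0$, $\Xi$ is an embedding on $\{s\ge s_1,\ |v|\le c(s_1)\}$.

The \emph{graph} of a small function $v(s,z)$ is the hypersurface generated by $(\Xi(s,v(s,z)),z)$. Let $\cM(v)$ be $q$ minus its mean curvature $\cH$. The linearization of $\cM$ at $0$ is the operator $L$ of $\Sigma\times\R$.

Let $T:\overline\cB\to\R$ be the invariant continuous function which is constant on leaves and satisfies $T(\Xi(s_0,\tau))=\tau$. The singular leaf is $\{T=0\}$, the normal of the leaf $\{T=\tau\}$ points out of $\{T<\tau\}$, and $T$ has no local extremum in $\cB$.

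For a function $v$ on a strip $I\times\R$ with $I\subset[s_0/2,\infty)$, let $[v]_k(s,z)$ be its $C^{k,1/2}$ norm on the part of the strip within distance $1$ of $(s,z)$. Set
$$\|v\|_{k,\beta}=\sup\ \jb s^\beta\big([v]_k+\jb z^2[\partial_zv]_k\big).$$
By default $I=[s_0/2,\infty)$. We write $\|v\|_k$ when $I$ is bounded or $v$ is a function of $z$ alone. Put $\beta=q/2-8$ and $\beta'=q/2+9$, so that $\beta'\le2\beta$. The expression $\cM(v)$ is a smooth function of $(s,v,Dv,D^2v)$, with derivatives bounded uniformly for $s\ge s_0/2$. Hence, for $\|v\|_{2,\beta}$ small,
\begin{equation}\label{E:quad}
\|\cM(v)-Lv\|_{0,\beta'}\le C\|v\|_{2,\beta}^2 .
\end{equation}

Let $M_0=(\Sigma\cap\overline\cB)\times\R$. An \emph{inner piece} is either $M_0$, or a smooth invariant hypersurface with $\cH=q$ which is properly embedded in $\overline\cB\times\R$, with boundary in $\partial\cB\times\R$. A function $\phi$ on an inner piece is \emph{tame} if $\int e^{-2|z|}|X|^{-2}\phi^2<\infty$. A function on $\Sigma\times\R$ is tame if its restriction to $M_0$ is.

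\begin{lemma}\label{L:tame}
{\rm(i)} A tame Jacobi field on $M_0$ is determined by its boundary values.

{\rm(ii)} Let $M_j$ be monotone inner pieces. Assume that for each $s_1\in(0,s_0)$ the part of $M_j$ in $\{|X|\ge|\gamma(s_1)|\}$ is eventually a graph, of a function tending to $0$ in $C^{3,1/2}([s_1,s_0]\times\R)$. Let $\phi_j$ be invariant tame Jacobi fields on $M_j$ whose boundary values have $C^{2,1/2}$ norm at most $C\jb z^2$ on each interval $[z,z+1]$. Then the $\phi_j$ are eventually bounded in $C^{2,1/2}$ on each compact subset of $(0,s_0]\times\R$, and every subsequential limit is a tame Jacobi field on $M_0$.
\end{lemma}

\pf Let $\phi$ be tame on a monotone inner piece and vanish on its boundary. Apply Lemma \ref{L:stable} and (\ref{E:gs}), with $\chi$ equal to $e^{-|z|}$ cut off where $|z|$ is large and where $|X|$ is small. By tameness the cut-off errors tend to $0$, and we obtain
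\begin{equation}\label{E:agmon}
\int e^{-2|z|}|X|^{-2}\phi^2\le\int e^{-2|z|}(L\phi)^2 .
\end{equation}
This proves (i). For (ii), subtract from $\phi_j$ its boundary values multiplied by a fixed cut-off function of $s$, and apply (\ref{E:agmon}). This bounds $\int e^{-2|z|}|X|^{-2}\phi_j^2$ uniformly. Elliptic estimates and Fatou's lemma finish the proof. \qedd

\section{Estimates for the outer and inner pieces}

\paragraph{4.1 The Jacobi equation on $\Sigma\times\R$.}
Let $\mathcal F$ be the space of functions $F(s,z)$ which vanish for $s\le s_0$ and satisfy $\|F\|_{0,\beta'}<\infty$.

\begin{proposition}\label{P:outer}
{\rm(i)} There is a linear operator $\cG$ on $\mathcal F$ such that $L\cG F=F$, $\|\cG F\|_{2,\beta}\le C\|F\|_{0,\beta'}$, and $\cG F$, $\partial_z\cG F$ are tame. If a bounded sequence $F_j$ in $\mathcal F$ converges locally uniformly to $F$, then $\cG F_j\to\cG F$ in $C^2_{\rm loc}$.

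{\rm(ii)} There is a Jacobi field $v_0$ on $\Sigma\times\R$ with $\|v_0\|_{2,\beta}<\infty$ and with $v_0$, $\partial_zv_0$ tame, whose trace $g_0=v_0(s_0,\cdot)$ is odd and satisfies $g_0'\le-c\jb z^{-2}$ for some $c>0$.
\end{proposition}

\pf Let $\mu(s)=(r\rho)^q$ along $\gamma$. Then
$$\mu^{1/2}L\mu^{-1/2}=\partial_s^2+\partial_z^2+q-V(s),\qquad
V=\frac{(\mu^{1/2})''}{\mu^{1/2}}+q-|A|^2 .$$
The function $s^2V$ is analytic at $0$, with value $q(q-3)$. By Lemma \ref{L:far}, as $s\to\infty$,
$$V=\frac{l^2-1/4}{\hat s^2}+V_1,\qquad V_1=O(s^{-20}),\qquad l=\frac{q-1}2,$$
where $\hat s=s-\lim(s-r)$. By (\ref{E:nomode}),
\begin{equation}\label{E:pos}
\int\phi'^2+V\phi^2\,ds\ge q\int s^{-2}\phi^2\,ds\qquad\text{for }\phi\in C_c^\infty(0,\infty).
\end{equation}
The Fourier transform in $z$ leads to the operators $P_\lambda=-\partial_s^2+V-\lambda$, with $\lambda=q-\xi^2\le q$.

\step{Step 1, Solutions of $P_\lambda\psi=0$ for $-1\le\lambda\le q$}
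The method of Frobenius gives a real solution $\varphi_\lambda=s^\sigma(1+O(s))$, analytic in $\lambda$, where $\sigma>1$ and $\sigma(\sigma-1)=q(q-3)$.

Let $K_a$ be the modified Bessel function and put $k_a(\zeta)=\zeta^aK_a(\zeta)$. For $a>0$, the function $k_a$ is continuous and has no zero on $\{\operatorname{Re}\zeta\ge0\}$. There $|k_a|$ is comparable to $(1+|\zeta|)^{a-1/2}e^{-\operatorname{Re}\zeta}$, and $k_a'=-\zeta k_{a-1}$ (see \cite{W}). Let $\kappa=\sqrt{-\lambda}$ for $\lambda\le0$ and $\kappa=i\sqrt\lambda$ for $\lambda>0$. The function $\psi^0=\hat s^{1/2-l}k_l(\kappa\hat s)$ solves the equation with $V_1$ omitted. Its modulus is comparable to the nonincreasing function $(|\kappa|+1/\hat s)^{l-1/2}e^{-\hat s\operatorname{Re}\kappa}$. Also
$\partial_\lambda\,k_a(\kappa\hat s)=\frac12\hat s^2k_{a-1}(\kappa\hat s)$, including at $\lambda=0$ when $a>1$. Hence $\psi=\psi^0$ satisfies, for $\tau$ large,
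\begin{equation}\label{E:psi}
|\psi(t)|\le C|\psi(\tau)|\quad(t\ge\tau),\qquad
|\partial_\lambda^j\psi(\tau)|\le C\tau^{2j}|\psi(\tau)|\quad(j\le3).
\end{equation}
The second bound also holds for $j=4$. The product $\psi_\lambda=\psi^0h$ solves $P_\lambda\psi=0$ if
$$h(s)=1+\int_s^\infty V_1(t)\,h(t)\int_s^t\frac{\psi^0(t)^2}{\psi^0(\tau)^2}\,d\tau\,dt .$$
For $s_1$ large, the integral operator has norm at most $1/3$ on bounded functions on $[s_1,\infty)$, and it is $C^3$ in $\lambda$. So there is a solution $h$, of class $C^3$ in $\lambda$ in the supremum norm, with $|h-1|\le1/2$. Thus $\psi_\lambda$ satisfies (\ref{E:psi}) on $[s_1,\infty)$. We extend it to $(0,\infty)$ as a solution.

The Wronskian $W=\varphi_\lambda'\psi_\lambda-\varphi_\lambda\psi_\lambda'$ never vanishes. For $\lambda>0$, the reason is that $\psi_\lambda$ is asymptotic to a nonzero multiple of $e^{-i\sqrt\lambda s}$, so it is not a multiple of a real function. For $\lambda\le0$, $W=0$ would give a nonzero solution $\varphi$ with $\varphi/s\in L^2$. Cutting it off near $0$ and $\infty$ would contradict (\ref{E:pos}).

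\step{Step 2, A right inverse of $P_\lambda$}
Consider the Hilbert spaces
$$\mathcal X=\{F:\ F=0\text{ on }(0,s_0),\ \jb s^8F\in L^2\},\qquad
\mathcal Y=\{u:\ s^{-1}\jb s^{-7}u\in L^2\}.$$
For $-1\le\lambda\le q$, the kernel $\Gamma_\lambda(s,t)=\varphi_\lambda(\min(s,t))\,\psi_\lambda(\max(s,t))/W$ defines a right inverse of $P_\lambda$. For $s\ge s_1$,
\begin{equation}\label{E:phi}
\varphi_\lambda(s)=\psi_\lambda(s)\Big(\frac{\varphi_\lambda(s_1)}{\psi_\lambda(s_1)}+W\int_{s_1}^s\psi_\lambda^{-2}\Big).
\end{equation}
With (\ref{E:psi}) this gives $|\partial_\lambda^j\Gamma_\lambda|\le C\min(s,1)(1+s+t)^7$ for $j\le3$ and $t\ge s_0$. So these inverses form a $C^3$ family of Hilbert--Schmidt operators from $\mathcal X$ to $\mathcal Y$.

For $\lambda\le-1/2$ we use $(P-\lambda)^{-1}$, where $P\ge0$ is the Friedrichs extension of $P_0$. By (\ref{E:pos}) we have $\|u\|_{\mathcal Y}\le\|P^{1/2}u\|_{L^2}$. So the $j$-th derivative of this family has norm at most $C|\lambda|^{-j}$. We join the two families by a partition of unity in $\lambda$. The result is a family of right inverses $\mathcal R(\lambda):\mathcal X\to\mathcal Y$ such that $\xi\mapsto\mathcal R(q-\xi^2)$ is bounded on $\R$, together with its first three derivatives.

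\step{Step 3, Proof of (i)}
Such a multiplier is bounded on Hilbert-space-valued $H^{-3}(\R)$. Conjugating by the Fourier transform, we get a bounded operator
$$\mathcal S:L^2(\jb z^{-6}dz;\mathcal X)\to L^2(\jb z^{-6}dz;\mathcal Y)$$
which commutes with translations in $z$, hence with $\partial_z$. Put $\cG F=-\mu^{-1/2}\operatorname{Re}\mathcal S(\mu^{1/2}F)$. Then $L\cG F=F$.

Suppose $\|F\|_{0,\beta'}\le1$. Away from $s=0$, $\mu^{1/2}$ is comparable to $s^{q/2}$. So for every $z_0$,
$$|\mu^{1/2}F|\le C\jb s^{-9},\qquad
|\mu^{1/2}\partial_zF|\le C\jb s^{-9}\jb{z_0}^{-2}\jb{z-z_0}^2 .$$
Apply the bound for $\mathcal S$ after translating by $z_0$. It shows that $\cG F$ and $\partial_z\cG F$ are tame. It also shows that their $L^2$ norms near a point $(s,z_0)$ with $s\ge s_0/4$ are at most $C\jb s^{-\beta}$ and $C\jb s^{-\beta}\jb{z_0}^{-2}$ respectively. Interior Schauder estimates give the bound in (i). The continuity statement follows from dominated convergence in $L^2(\jb z^{-6}dz;\mathcal X)$.

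\step{Step 4, Proof of (ii)}
Let $b\ge0$ be a nonzero even Schwartz function whose Fourier transform has compact support in $(-1,1)$. Let $g_0$ be the odd function with $g_0'=-b*\jb z^{-2}$. Then $-g_0'$ is comparable to $\jb z^{-2}$.

For $|\xi|\le2$ and $\lambda=q-\xi^2$ we have $\varphi_\lambda(s_0)\ne0$. Otherwise $\mu^{-1/2}\varphi_\lambda\cos\xi z$ would contradict Lemma \ref{L:tame}(i). In this range $|\psi_\lambda|$ is comparable to $1$ on $[s_1,\infty)$, so $\lambda\mapsto\varphi_\lambda\in\mathcal Y$ is $C^3$, by (\ref{E:psi}) and (\ref{E:phi}). Take an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define $\mu^{1/2}v_0$ by applying to $g_0$ the $\mathcal Y$-valued multiplier $\chi(\xi)\mu(s_0)^{1/2}\varphi_\lambda/\varphi_\lambda(s_0)$. Then $v_0$ is a Jacobi field with trace $g_0$, and it is estimated as in Step 3. \qedd

\paragraph{4.2 Smooth inner pieces.}
Call $g\in C^{3,1/2}(\R)$ \emph{admissible} if $g'<0$ and the limits $\tau_-=g(+\infty)$, $\tau_+=g(-\infty)$ are interior values of $T$ with $\tau_-<0<\tau_+$. For such $g$ put
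$$G=\{X\in\overline\cB:\ \tau_-<T(X)<\tau_+\}.$$
This region contains the origin and lies between two smooth leaves.

\begin{proposition}\label{P:inner}For admissible $g$ there is a unique solution $u_g\in C^{3,1/2}_{\rm loc}(G)$ of {\rm(\ref{E:graph})} such that
\begin{enumerate}
\item[\rm(a)] $g(u_g)=T$ on $G\cap\partial\cB$;
\item[\rm(b)] $u_g\to\mp\infty$ as $T\to\tau_\pm$;
\item[\rm(c)] the subgraph of $u_g$, together with $\{T\le\tau_-\}\times\R$, is a minimizer in $\cB\times\R$.
\end{enumerate}
It is invariant. If admissible functions $g_j$ are bounded in $C^{3,1/2}$ and tend uniformly to $g$, then $u_{g_j}\to u_g$ locally uniformly on $G$.
\end{proposition}

\pf Extend $g^{-1}$ by $+\infty$ on $(-\infty,\tau_-]$ and by $-\infty$ on $[\tau_+,\infty)$. Let $u_j$ solve (\ref{E:graph}) on $\cB$ with boundary data $g^{-1}(T)$ truncated at $\pm j$. It is invariant, by uniqueness. Along a subsequence, the subgraphs converge to a minimizer $U$, which is the subgraph of a function $u:\cB\to[-\infty,\infty]$.

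\step{Step 1, Bounds near $\partial\cB$}
Each point of $\partial\cB$ has arbitrarily small neighborhoods $K=\overline\cB\setminus B'$, where $B'$ is an open ball of radius $1/2$. Let $t\in[1/2,3/4]$ be the distance to the center of $B'$, and let $h=\frac12\operatorname{arccosh}2t$. Then $0\le h\le1$, $h$ has infinite slope at $\partial B'$, and
$$\dv\frac{Dh}{\sqrt{1+|Dh|^2}}=\frac{m-2}{2t^2}>q .$$
So the maximum of $u_j+h$ and the minimum of $u_j-h$ over $K$ are attained on $\partial\cB$. Hence
\begin{equation}\label{E:bdry}
\min_{K\cap\partial\cB}u_j-1\le u_j\le\max_{K\cap\partial\cB}u_j+1\qquad\text{on }K .
\end{equation}

\step{Step 2, The sets where $u$ is infinite}
Let $Z=\{u=+\infty\}$, taken with its open representative. The set $Z\times\R$ is a limit of vertical translates of $U$, so $Z$ is a minimizer in $\cB$. By (\ref{E:bdry}), $Z$ is empty near each point of $\partial\cB$ where $T>\tau_-$, and its complement is empty near each point where $T<\tau_-$.

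Suppose that $\tau=\max_{\overline Z}T>\tau_-$. The maximum is attained at a point $X_0\in\cB\cap\partial Z$. We may assume $X_0\ne0$. Indeed, if $X_0=0$ then $Z\subset\{T<0\}$, and every tangent cone of $Z$ at $0$ is a nonempty invariant minimizing cone in $\{\rho<r\}$, hence equals $\{\rho<r\}$. By (F2), the profile of $\partial Z$ is then an orbit issuing from the rest point $p$. So it coincides with $\gamma$ near $0$, and the maximum is attained at other points too.

By (F2), $\partial Z$ contains the leaf $\{T=\tau\}\cap\cB$. This leaf reaches $\partial\cB$, a contradiction. The same argument applies to the minimum of $T$ on the complement of $Z$, and to the set $\{u>-\infty\}$. Therefore, up to null sets,
$$\{u=+\infty\}=\{T<\tau_-\},\qquad\{u=-\infty\}=\{T>\tau_+\}.$$

\step{Step 3, Existence}
Suppose that $X_j\to X_0\in\cB$ and $u_j(X_j)\to+\infty$. The density estimate at $(X_j,u_j(X_j))$ shows that $Z$ has positive measure in every neighborhood of $X_0$, so $T(X_0)\le\tau_-$. With (\ref{E:bdry}), this shows that the $u_j$ are locally uniformly bounded above on $\{T>\tau_-\}$. Likewise they are locally uniformly bounded below on $\{T<\tau_+\}$. By (F1), $u$ is a solution on $G$ satisfying (a) and (c).

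Suppose that (b) fails at a point $X_0$ with $T(X_0)=\tau_-$. By (\ref{E:bdry}), $X_0\notin\partial\cB$. Since $u$ is bounded below near $X_0$, the boundary $\partial U$ meets the smooth hypersurface $\partial Z\times\R$. As $Z\times\R\subset U$, (F2) shows that $\partial U$ contains the vertical line over $X_0$. This contradicts the same lower bound. The case of $\tau_+$ is similar.

\step{Step 4, Uniqueness and continuity}
Let $u_1,u_2$ satisfy (a)--(c), and put $N_i=-Du_i/\sqrt{1+|Du_i|^2}$. By (F2), the vertical translates of either graph converge smoothly in $\cB\times\R$ to $\{T=\tau_\pm\}\times\R$. Hence $N_1-N_2\to0$ at each point of these two leaves inside $\cB$. The bounded vector field $\arctan(u_1-u_2)(N_1-N_2)$ thus tends to zero at almost every boundary point of $G$. Its divergence is
$$\frac{\langle Du_1-Du_2,\,N_1-N_2\rangle}{1+(u_1-u_2)^2}\le0 ,$$
so it vanishes. Therefore $Du_1=Du_2$, and $u_1=u_2$.

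Steps 1--3 are unchanged if the data of $u_j$ are formed from $g_j$ and truncated at any levels tending to infinity. We may choose these levels so that $u_j$ is within $1/j$ of $u_{g_j}$ on compact sets exhausting $G$. Uniqueness then gives $u_{g_j}\to u_g$. \qedd

By (b), the graph $M_g$ of $u_g$ is a smooth inner piece.

\paragraph{4.3 Inner pieces with small boundary data.}
The next result says that, away from the singular line, the change of topology is invisible to first order.

\begin{proposition}\label{P:lin}
Fix $C_0>0$. Let $v$ be an invariant Jacobi field on $M_0$, with $v$ and $\partial_zv$ tame, whose boundary value $g$ is admissible and satisfies $\|g\|_2\le C_0\eps$. For small $\eps$, the part of $M_g$ in $\{|X|\ge|\gamma(s_0/2)|\}$ is the graph of a function $v_g$, and
$$\|v_g-v\|_2=o(\eps)\quad\text{on }[s_0/2,s_0]\times\R$$
as $\eps\to0$, uniformly in $v$.
\end{proposition}

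\pf \textbf{Step 1, $M_g$ is close to $M_0$.~}
The normal of $M_g$, extended to be independent of $z$, is a unit vector field with divergence $q$. Apply the divergence theorem on the part of the subgraph over $G$ where $z$ lies in an interval $I$. The area of $M_g\cap\{z\in I\}$ is then at most
$$|I|\,\big(\operatorname{area}\{T=\tau_-\}+\operatorname{area}(G\cap\partial\cB)+q|G|\big)+2|G| .$$
As $\eps\to0$ this tends to the area of $M_0\cap\{z\in I\}$. The minimizers in (c) tend to $\{T<0\}\times\R$, uniformly under vertical translations. By lower semicontinuity of perimeter, arbitrary vertical translates of $M_g$ therefore converge as measures to $M_0$, up to the boundary. By (F3) and Schauder estimates, for each $s_1>0$ the part of $M_g$ in $\{|X|\ge|\gamma(s_1)|\}$ is eventually the graph of a function $v_g$, and $v_g\to0$ in $C^{3,1/2}([s_1,s_0]\times\R)$. By (a), $v_g(s_0,\cdot)=g$.

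\step{Step 2, $M_g$ is monotone}
Since $\nu_z$ is a positive Jacobi field, $Q\ge0$ on $M_g$. By Step 1, $\nu_\rho>0$ on $\partial M_g$, so $\phi=\min(\nu_\rho,0)$ vanishes there. From (\ref{E:gs}) and (\ref{E:Lnu}),
$$q\int\rho^{-2}\chi^2\phi^2\le\int\phi^2|\nabla\chi|^2 .$$
The area of $M_g$ grows linearly in $z$, so we may take $\chi=e^{-|z|}$. This forces $\phi=0$. The same argument gives $\nu_r\le0$.

\step{Step 3, The $z$-derivative}
Take any sequences $\eps_j\to0$ and $z_j\in\R$, with fields $v_j$ as in the statement and boundary values $g_j$. Put $a_j=\eps_j\jb{z_j}^{-2}$ and translate so that $z_j$ becomes $0$. On $M_{g_j}$, the Jacobi field $-\nu_z$ is bounded, hence tame. On the graphical part it equals $\partial_zv_{g_j}\,\langle\partial_v\Xi,\nu\rangle$, and the second factor tends to $1$ in $C^{2,1/2}$.

Since $\jb{z+z_j}^{-2}\le2\jb{z_j}^{-2}\jb z^2$, Lemma \ref{L:tame}(ii) applies both to $-\nu_z/a_j$ on $M_{g_j}$ and to $\partial_zv_j/a_j$ on $M_0$. Along any subsequence where both converge, the limits have the same boundary values, so they agree. Hence
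$$e_j=\partial_z(v_{g_j}-v_j)/a_j\to0$$
locally uniformly on $(0,s_0]\times\R$. Now $e_j=0$ at $s=s_0$. Also $\partial_zv_{g_j}$ solves the linearization of $\cM=0$ at $v_{g_j}$, whose coefficients tend to those of $L$ in $C^{0,1/2}$. So $Le_j\to0$ locally in $C^{0,1/2}$, and boundary Schauder estimates give $e_j\to0$ locally in $C^{2,1/2}$. As the sequences were arbitrary,
\begin{equation}\label{E:dz}
\sup\ \jb z^2[\partial_z(v_g-v)]_2=o(\eps)\quad\text{on }[s_0/2,s_0]\times\R .
\end{equation}

\step{Step 4, The limit at $z=+\infty$}
For small $\tau$, let $\ell_\tau(s)$ be the function whose graph is the leaf $\{T=\tau\}$ away from the origin. Apply Lemma \ref{L:tame} to the pieces $\{T=\tau\}\times\R$, $\tau\ne0$, and to the Jacobi fields obtained by varying $\tau$. It shows that $\partial_\tau\ell_\tau\to J$ as $\tau\to0$, where $J(s)$ is the tame Jacobi field on $M_0$ with boundary value $1$. These functions solve ordinary differential equations, so the convergence is smooth. Hence $\ell_\tau=\tau J+o(\tau)$ in $C^3[s_0/2,s_0]$.

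As $z\to+\infty$, $v_g(\cdot,z)\to\ell_{\tau_-}$. By Lemma \ref{L:tame} applied to translates of $v$, also $v(\cdot,z)\to\tau_-J$. The two limits differ by $o(\eps)$. Integrating (\ref{E:dz}) in $z$ completes the proof. \qedd

\section{Existence and index growth results}

\paragraph{5.1 Joining the pieces.}

\begin{theorem}\label{T:core}
For $q\ge q_0$ there is a smooth, invariant, properly embedded hypersurface $M\subset\R^{m+1}$ with $\cH=q$ such that:
\begin{enumerate}
\item[\rm(1)] $M$ is diffeomorphic to $\R^m$;
\item[\rm(2)] $M\subset\{\rho\le2\}$, and for large $r$ it is a graph over the cylinder $\rho=1$ which tends to zero in $C^2$ as $r\to\infty$, uniformly in $z$;
\item[\rm(3)] as $t\to\pm\infty$, the translates $M-(0,t)$ converge locally in $C^2$ to products of smooth hypersurfaces of $\R^m$ with $\R$.
\end{enumerate}
\end{theorem}

\pf \textbf{Step 1, The fixed point.~}
Let
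$$\mathcal K=\{F\in\mathcal F:\ \|F\|_{0,\beta'}\le\eta\eps\}.$$
This set is convex, and it is compact for locally uniform convergence. For $F\in\mathcal K$ put $v=\eps v_0+\cG F$ and $g=v(s_0,\cdot)$. By Proposition \ref{P:outer} we can fix $\eta>0$ so that, for all small $\eps$, the function $g$ is admissible and $\|g\|_2\le C_0\eps$. Since $F$ vanishes on $M_0$, Proposition \ref{P:lin} applies to $v$.

Extend $v_g-v$ from $[s_0/2,s_0]\times\R$ to a function $e$ on $[s_0/2,\infty)\times\R$ vanishing for $s\ge2s_0$. We do this by the usual reflection in $s$ which matches two derivatives, followed by a cut-off. The extension operator is linear and commutes with $\partial_z$, so $\|e\|_{2,\beta}=o(\eps)$. For $s\ge s_0/2$ define
$$\Phi(F)=F-\cM(v+e)=-Le-\big(\cM(v+e)-L(v+e)\big).$$
For $s\le s_0$ we have $F=0$ and $v+e=v_g$, so $\Phi(F)=0$ there. By (\ref{E:quad}), $\|\Phi(F)\|_{0,\beta'}=o(\eps)$ uniformly on $\mathcal K$. We fix $\eps$ so small that $\Phi(\mathcal K)\subset\mathcal K$.

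The map $\Phi$ is continuous. Indeed, if $F_j\to F$ in $\mathcal K$, then $v_j\to v$ in $C^2_{\rm loc}$. Since $|g_j'|\le C\jb z^{-2}$, the traces $g_j$ converge uniformly to $g$. By Proposition \ref{P:inner} and the uniform $C^{2,1/2}$ bounds, $v_{g_j}\to v_g$ locally in $C^2$. Hence $\Phi(F_j)\to\Phi(F)$.

The Schauder--Tychonoff theorem gives a fixed point, for which $\cM(v+e)=0$. Let $M$ be the union of $M_g$ and the graph of $v+e$. The two agree for $s_0/2\le s\le s_0$. For $s>s_0$ the graph is embedded and lies outside $\overline\cB\times\R$. So $M$ is properly embedded with $\cH=q$, and it is smooth by elliptic regularity.

Property (2) follows from Lemma \ref{L:far} and the bound on $\|v+e\|_{2,\beta}$. Property (3) holds on the graphical part because $\jb z^{-2}$ is integrable, and in $\cB\times\R$ by Step 4 of the proof of Proposition \ref{P:inner}.

\step{Step 2, The topology}
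The piece $M_g$ is diffeomorphic to $G$, and $M$ is obtained from it by attaching the collar $\partial M_g\times[s_0,\infty)$. So $M$ is diffeomorphic to the open set $G^\circ=G\cap\cB$.

On the leaves $\{T=\tau_\pm\}$, the outer normal of $G$ is never $-X/|X|$. Indeed, it equals $X/|X|$ at the initial points of the two profiles, and elsewhere $R'>0$. By a partition of unity there is therefore a smooth vector field $Y$ on $\overline\cB$ which equals $X$ near $0$, satisfies $\langle Y,X\rangle>0$ for $X\ne0$, and points out of $G$ along these two leaves. Its backward flow preserves $G^\circ$ and carries every point towards $0$.

Multiply $Y$ by a positive function on $G^\circ$, equal to $1$ near $0$, so that its flow $\Psi_t$ on $G^\circ$ is complete. For $X\in\R^m$, the point $\Psi_t(e^{-t}X)$ is independent of $t$ once $t$ is large. This defines a diffeomorphism from $\R^m$ onto $G^\circ$. \qedd

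\paragraph{5.2 Index growth: proof of Theorem \ref{T:main}.}
Let $M'=M\times\R^{n-m}$, with $M$ as in Theorem \ref{T:core}. It is properly embedded in $\R^{n+1}$, it is diffeomorphic to $\R^n$, and it has $\cH=q$. By (2) and (3), its second fundamental form is bounded and it lies at finite Hausdorff distance from the subspace $\{y=0\}=\R^d$.

Tile $\R^d$ by cubes $K$ of side $\ell$. On the piece $K\times S^q$ of the cylinder, the eigenvalues of $-L$ are
$$\pi^2|k|^2/\ell^2+j(j+q-1)-q,\qquad j\ge0,$$
where $k$ has positive integer entries for the Dirichlet problem and nonnegative integer entries for the Neumann problem. Let $N_D(\ell)$ count the negative Dirichlet eigenvalues, and let $N_N(\ell)$ count the nonpositive Neumann eigenvalues. Only $j=0$ contributes, apart from $q+1$ Neumann eigenvalues with $j=1$ and $k=0$. Counting lattice points, we find that both $N_D(\ell)/\ell^d$ and $N_N(\ell)/\ell^d$ tend to
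$$c_d=\omega_d\big(\sqrt q/2\pi\big)^d\qquad\text{as }\ell\to\infty .$$

Fix $\ell$, and let $a$ be a large multiple of $\ell$. By (2), the part of $M'$ over any cube outside $\{x\in[-a,a]^{q+1}\}$ has Dirichlet index at least $N_D(\ell)$ and Neumann index at most $N_N(\ell)$.

Cut the remaining part of $M$ at the levels $|z|=z_1,z_1+1,\dots$, with $z_1$ large, and multiply the resulting compact pieces by unit cubes of $\R^{n-m}$. By (3), these products have uniformly bounded Neumann index. Only $O(R^{d-q-1})$ of them meet $B(R)$.

The set $M'\cap B(R)$ lies between the parts of $M'$ over the balls of radii $R-2$ and $R$ in $\R^d$. Dirichlet--Neumann bracketing therefore gives, as $R\to\infty$,
$$\omega_d\frac{N_D(\ell)}{\ell^d}-o(1)\le\frac{\ind(M'\cap B(R))}{R^d}\le\omega_d\frac{N_N(\ell)}{\ell^d}+o(1).$$
Since $\ell$ is arbitrary, the quotient tends to $\omega_dc_d$. The dilated hypersurface $(q/n)M'$ has cmc $1$, and the dilation multiplies this limit by $(n/q)^d$. This is (\ref{E:growth}). \qedd

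\paragraph{5.3 Hyperbolic space: proof of Theorem \ref{T:hyp}.}
Here a noncompact symmetry group is available, and an equivariant construction in the manner of \cite{H} suffices. Let $\sigma$ be the distance to a totally geodesic plane $\HH^2$, and let $(t,x)$ be horocyclic coordinates on that plane. The metric of $\HH^{n+1}$ is
$$\cosh^2\sigma\,(dt^2+e^{2t}dx^2)+d\sigma^2+\sinh^2\sigma\,g_{S^{n-2}} .$$
Consider hypersurfaces invariant under translations in $x$ and rotations of $S^{n-2}$. Put $a(\sigma)=\cosh^2\sigma\sinh^{n-2}\sigma$. A profile curve $(t(s),\sigma(s))$, parametrized by arclength, gives cmc $H$ when
$$t'=\frac{\cos\theta}{\cosh\sigma},\qquad\sigma'=\sin\theta,\qquad
\theta'=\frac{a_\sigma}a\cos\theta-\frac{\sin\theta}{\cosh\sigma}-nH .$$
Take the regular solution leaving $(t,\sigma)=(0,0)$ with $\theta=\pi/2$. It generates a hypersurface which is smooth at $\sigma=0$. The quantity
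$$E=a(\sigma)\cos\theta-nH\int_0^\sigma a$$
vanishes at $s=0$, because $n\ge3$, and it satisfies $E'=a\sin^2\theta/\cosh\sigma$. So $E$ is positive and nondecreasing for $s>0$.

Now $a(0)=0$, and $n\int_0^\sigma a\sim a(\sigma)$ as $\sigma\to\infty$. Since $H>1$, a positive lower bound for $E$ confines $\sigma$ to a compact subset of $(0,\infty)$ and bounds $\cos\theta$ below by a positive constant. Hence the solution exists for all $s$, and $t$ increases strictly to $+\infty$.

The hypersurface is therefore the properly embedded set $\{t\ge0,\ \sigma=f(t)\}$, where $f$ is bounded, $f(0)=0$ and $f>0$ for $t>0$. It is diffeomorphic to $\R\times\R^{n-1}$, with $x$ as the first coordinate and $s$ as the radius in the second factor. It lies at finite Hausdorff distance from the complement of a horodisk in $\HH^2$, so its asymptotic boundary is the circle at infinity of $\HH^2$. \qedd

\textbf{Remark.~} The hypothesis that ends stay near geodesic rays, used in \cite{KKMS} and \cite{BLR} to obtain Delaunay asymptotics, is thus needed in every ambient dimension greater than three.

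\end{document}
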